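\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}

\title{An existence theorem for Ricci flows coming out of\\ Finsler manifolds and polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension $n\ge3$ and let $\omega$ be a slowly decaying modulus with $\int_0^1\omega(t)\,dt/t=\infty$. We prove that every reversible Finsler metric on $M$ is the initial condition, in the sense of distances, of a noncollapsed Ricci flow with $|\Rm|\le\omega(t)/t$ and scalar curvature bounded below. The condition on the integral is necessary. We also determine which polyhedra $X$ with $\dim X\ne n$ are initial conditions of Ricci flows on $M$ with $|\Rm|=o(1/t)$: they are those with $\dim X<n$ which receive a $\pi_1$-surjective map from $M$. In particular, every finite connected polyhedron is the initial condition of a Ricci flow of positive scalar curvature. The proof uses an explicit drawstring, a sharp estimate for the way the flow dissolves it, an iteration over separated scales, and a folding construction of piecewise linear maps with connected fibers.
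\end{abstract}

\tableofcontents

\section{Introduction}

The Ricci flow $\partial_tg=-2\Ric(g)$ was introduced by Hamilton \cite{Ham82} to deform smooth Riemannian metrics. It has since become a standard way of smoothing singular spaces. For this one looks for a flow, defined for $t>0$, whose distances converge to those of the given space as $t\to0$. It is a basic open problem to describe the metric spaces for which such a flow exists; see the surveys \cite{Top14,Sim24}.

In this paper we show that such a flow exists for all closed reversible Finsler manifolds of dimension at least three (Theorem~\ref{main}) and for all finite connected polyhedra. In fact we identify the manifolds which can carry a flow with curvature $o(1/t)$ out of a given polyhedron, apart from one borderline dimension (Theorem~\ref{poly}). No curvature assumption is made on the initial space. Nevertheless, our flows have scalar curvature bounded below, and their curvature can blow up at essentially any rate which is not integrable in time.

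Earlier existence results mostly concern rough Riemannian metric tensors \cite{Sim02,KL,BG}, surfaces \cite{Ric,TY,FR}, or spaces with lower curvature bounds, such as noncollapsed limit spaces and nonnegatively curved polyhedra \cite{ST,BCW,LMPS}. In the last case the flows satisfy
\begin{equation}\label{classical}
|\Rm|\le C/t\qquad\text{and}\qquad\Ric\ge-C .
\end{equation}
Under \eqref{classical}, the initial space is homeomorphic to the manifold which carries the flow \cite[Lemma 3.1]{ST}. Moreover, the flow is smooth down to time zero wherever the initial space is a smooth Riemannian manifold \cite{DSS}. Under stronger lower bounds the flow was recently shown to be unique \cite{Flo,FLS}. Deruelle, Schulze and Simon asked whether the lower Ricci bound in their theory can be weakened \cite[Problems 1.1 and 1.8]{DSS}. It cannot simply be dropped, because of a nonstatic flow out of the Euclidean plane \cite{TY,LT1}. The scalar curvature of that flow is not bounded below.

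The work closest to ours concerns \emph{drawstrings}, which are modifications of a metric that shorten a curve and almost preserve a lower scalar curvature bound. They were found by Lee, Naber and Neumayer for $n\ge4$ \cite{LNN} and by Kazaras and Xu for $n=3$ \cite{KX1,KX2}. Dense families of drawstrings give \emph{sequences} of metrics which converge to the taxicab metric \cite{LNN}, or to a prescribed conformal multiple of a given metric \cite{LT2,KX2}. Flowing such a sequence and passing to the limit does not solve our problem. The drawstrings dissolve in times tending to zero, so the limiting flow forgets them (compare \cite{Top19}). We need a single flow which is close to the target at \emph{all} small times.

\subsection{Flow and metric definitions}

Throughout, $M$ is a closed connected smooth manifold of dimension $n\ge3$. We write $d_g$, $R(g)$ and $\inj(g)$ for the distance, scalar curvature and injectivity radius of a Riemannian metric $g$. A smooth Ricci flow $(g(t))_{t\in(0,T]}$ on $M$ \textbf{comes out of} a compact metric space $X$ if $(M,d_{g(t)})\to X$ in the Gromov--Hausdorff sense as $t\to0$.

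\begin{defn}
A \textbf{modulus} is a nondecreasing function $\omega:(0,1]\to(0,1]$ such that $\omega(0^+)=0$ and $t^{-1/4}\omega(t)$ is nonincreasing. It is \textbf{Dini} if $\int_0^1\omega(t)\,dt/t<\infty$. A Ricci flow on $(0,T]$, $T\le1$, is \textbf{$\omega$-controlled} if
\[
\sup_M|\Rm(g(t))|\le\frac{\omega(t)}t\qquad\text{and}\qquad\inj(g(t))\ge\sqrt{\frac t{\omega(t)}},\qquad\forall t\in(0,T].
\]
It is \textbf{strictly} $\omega$-controlled if both inequalities are strict.
\end{defn}

For example, a modulus which equals $(\log\frac1t)^{-p}$ near zero is Dini exactly when $p>1$. Every modulus is continuous and satisfies $\omega(t)/t\to\infty$ as $t\to0$.

\begin{defn}
A \textbf{length element} is an upper semicontinuous function $F:TM\to[0,\infty)$ which is a seminorm on each tangent space. We set $\ell_F(\gamma)=\int F(\dot\gamma)$, and we let $d_F(x,y)$ be the infimum of $\ell_F$ over piecewise smooth paths from $x$ to $y$. We write $F<g$ if $F(\xi)<|\xi|_g$ for all $\xi\ne0$.
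\end{defn}

Continuous reversible Finsler metrics are length elements. So is $F=0$; in general $d_F$ is only a pseudometric.

\begin{defn}
A \textbf{Finsler polyhedron} is a finite connected simplicial complex $X$ with a continuous field of norms on each closed simplex, compatible with restriction to faces. The distance $d_X$ is the infimum of the lengths of paths made of finitely many smooth pieces, each lying in a simplex.
\end{defn}

This class contains the finite connected piecewise Euclidean complexes and the compact connected Riemannian manifolds, with or without boundary.

\subsection{Main results}

\begin{theorem}\label{main}
Let $\omega$ be a modulus which is not Dini and let $F$ be a length element on $M$. Let $\bar g$ be a Riemannian metric with $F<\bar g$ and let $\kappa<\min R(\bar g)$. There exist $T=T(\bar g,\omega)>0$, an $\omega$-controlled Ricci flow $(g(t))_{t\in(0,T]}$ on $M$ with $R(g(t))\ge\kappa$, and a homeomorphism $\Theta:M\to M$ such that
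\begin{equation}\label{attain}
\lim_{t\to0}\ \sup_{x,y\in M}\big|d_{g(t)}(\Theta(x),\Theta(y))-d_F(x,y)\big|=0 .
\end{equation}
One can take $\Theta$ arbitrarily close to the identity and, at the same time, $g(t)$ arbitrarily close to the Ricci flow of $\bar g$ in $C^\infty_{\mathrm{loc}}(M\times(0,T])$.
\end{theorem}

Any Riemannian metric satisfies $F<\bar g$ after it is multiplied by a large constant. So the theorem applies to every $F$, and one can take $\kappa>0$ whenever $M$ admits positive scalar curvature. Degenerate length elements lead to the following classification.

\begin{theorem}\label{poly}
Let $X$ be a Finsler polyhedron with $\dim X\ne n$. The following are equivalent.
\begin{enumerate}
\item[(a)] Some Ricci flow on $M$ with $t\sup_M|\Rm(g(t))|\to0$ as $t\to0$ comes out of $X$.
\item[(b)] We have $\dim X<n$, and some continuous map $M\to X$ is surjective on $\pi_1$.
\item[(c)] For each modulus $\omega$ which is not Dini, some $\omega$-controlled Ricci flow on $M$ comes out of $X$ and has scalar curvature bounded below, by a positive constant if $M$ admits positive scalar curvature.
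\end{enumerate}
\end{theorem}

\subsection{Sharpness and scope of the results}

The hypothesis on $\omega$ is necessary. If $\omega$ is Dini, then $\sup_M|\partial_tg|_{g(t)}$ is integrable at $t=0$, so $g(t)$ converges uniformly to a continuous Riemannian metric. Thus there is a dichotomy: for a Dini modulus all initial spaces of $\omega$-controlled flows are Riemannian, and for any other modulus every $d_F$ occurs.

The restriction $n\ge3$ is necessary too. On a surface, a lower scalar curvature bound puts us in the setting of \eqref{classical}, which rules out $F=0$, for instance. The last assertion of Theorem~\ref{main} forces $d_F\le d_{\bar g}$, by \eqref{shrink} below, so some hypothesis like $F<\bar g$ is also needed.

We do not describe the initial spaces of Ricci flows among all length spaces. Among polyhedra, we leave open the case $\dim X=n$, except when Theorem~\ref{main} applies directly.

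\subsection{Applications}

In this subsection $\omega$ is any modulus which is not Dini.

\begin{cor}
Let $X$ be a Finsler polyhedron and let $n\ge\max\{3,\dim X+1\}$. An $\omega$-controlled Ricci flow of uniformly positive scalar curvature on some closed $n$-manifold comes out of $X$. If $X$ is simply connected, the manifold can be taken to be $S^n$.
\end{cor}
\begin{proof}
A connected sum of $j$ copies of $S^1\times S^{n-1}$ admits positive scalar curvature \cite{GL}. It maps $\pi_1$-surjectively to a wedge of $j$ circles, and hence to $X$ if $j$ is large. If $X$ is simply connected, use a constant map on $S^n$. Now apply Theorem~\ref{poly}.
\end{proof}

For example, such flows on $S^3$ come out of a point, a tripod, and a square. So the topological conclusion drawn from \eqref{classical} fails if $\Ric\ge-C$ is replaced by $R\ge-C$, even when $|\Rm|\le\omega(t)/t$. The same is true of regularity at time zero and of uniqueness.

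\begin{cor}
For every smooth metric $g_0$ on $M$, some $\omega$-controlled Ricci flow on $M$ with scalar curvature bounded below has distances converging uniformly to a metric isometric to $d_{g_0}$, but does not converge uniformly to a continuous Riemannian metric as $t\to0$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{main} with $F=|\cdot|_{g_0}$ and $\bar g=4g_0$. Since $R\ge\kappa$, the function $e^{\kappa t}\Vol(g(t))$ is nonincreasing. By making $g$ close to the flow of $\bar g$ at a small fixed time, we get $\lim_{t\to0}\Vol(g(t))>\Vol(g_0)$. A continuous limiting metric would have volume $\Vol(g_0)$, since its volume is the Hausdorff measure of its distance.
\end{proof}

\subsection{Outline}

Section~\ref{sec:prelim} collects standard facts and proves a comparison estimate for the Ricci--DeTurck flow.

In Section~\ref{sec:main} we prove Theorem~\ref{main}. The basic step shortens a curve by a small but definite factor. The change is spread over so many scales that it contributes only $o(1)\,\omega(t)/t$ to the curvature of the flow; this is where the divergence of $\int\omega(t)\,dt/t$ enters. The step is almost invisible at any fixed positive time, and it almost does not increase distances at any time. We can therefore perform infinitely many steps, each at much smaller scales than the last, without undoing the earlier ones.

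In Section~\ref{sec:poly} we prove Theorem~\ref{poly}. We construct a piecewise linear map $M\to X$ with connected fibers and apply Theorem~\ref{main} to the pullback of the norms of $X$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Distances and injectivity radii}

The minimum of the scalar curvature is nondecreasing along a Ricci flow on $M$. If the flow satisfies $|\Rm|\le1/t$, then by \cite[Section 17]{Ham95} or \cite[Lemma 8.3]{Per},
\begin{equation}\label{shrink}
t\mapsto d_{g(t)}(x,y)+C_n\sqrt t\quad\text{is nondecreasing.}
\end{equation}
If $|\Rm(g)|\le r^{-2}$ and all $r$-balls have volume at least $vr^n$, then $\inj(g)\ge c(n,v)r$ \cite{CGT}. The function $g\mapsto\inj(g)$ is continuous in the smooth topology \cite{Ehr}.

\begin{lemma}\label{arcs}
Let $F$ be a length element and let $x\ne y$. Then $d_F(x,y)$ is the infimum of $\ell_F$ over smoothly embedded arcs from $x$ to $y$. If $x,y$ lie in open $n$-simplices of a smooth triangulation, the arcs can be taken transverse to it.
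\end{lemma}
\begin{proof}
If $\dot\gamma_i\to\dot\gamma$ in $TM$ boundedly and almost everywhere, then $\limsup\ell_F(\gamma_i)\le\ell_F(\gamma)$ by upper semicontinuity and Fatou's lemma. So we may first round the corners of a path, and then make a $C^1$-small perturbation to put it in general position. Since $n\ge3$, the result is embedded.
\end{proof}

\subsection{Estimates for the Ricci--DeTurck flow}

Fix a smooth Ricci flow $(g(t))_{t\in[0,T]}$, and use it to define norms and covariant derivatives. Constants $C,C_j$ may depend on this flow, while $C_n$ and $\e_n$ depend only on $n$. A family $\hat g(t)=g(t)+h(t)$ solves the Ricci--DeTurck flow with background $g(t)$ if
\begin{equation}\label{deturck}
\partial_th=\hat g^{ij}\nabla_i\nabla_jh+\nabla h*\nabla h+\Rm(g(t))*h .
\end{equation}
Here $*$ denotes certain contractions whose coefficients are universal smooth functions of $h$; see \cite[Section 2.1]{BG} or \cite[Appendix A]{BK}. The Ricci flow of $\hat g(0)$ is $\Psi_t^*\hat g(t)$, where $\Psi_0=\id$ and $\Psi_t$ is generated by a vector field of the form $\hat g^{-1}*\nabla h$.

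We use the following standard facts \cite[Appendix A]{BK}, which go back to \cite{Sim02}. There is a small $\e_n>0$ such that the solution with smooth initial value $|h(0)|<\e_n$ continues as long as $|h|\le\e_n$ and $t\le T$. Until then,
\begin{equation}\label{standard}
\sup|h(t)|\le e^{C(t-s)}\sup|h(s)|\quad(s\le t),\qquad|\nabla^jh(t)|\le C_jt^{-j/2}.
\end{equation}
The first inequality is the maximum principle for $|h|^2$, and the second is the interior estimate.

The next lemma says that $h(t)$ is close to any tensor which varies slowly at scale $\sqrt t$ and is close to $h(0)$ on average at that scale.

\begin{lemma}\label{compare}
If $\e_n$ is small enough, there is $T_0>0$, depending on the background, with the following property. Let $t\in(0,T_0]$ and $\beta\in(0,1]$, and let $h$ solve \eqref{deturck} on $[0,t]$ with $|h|\le\e_n$. Let $k$ be a time-independent symmetric $2$-tensor such that, with respect to $g(0)$,
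\begin{equation}\label{khyp}
|k|\le\e_n,\qquad\sqrt t\,|k|+\sum_{j=1}^4t^{j/2}|\nabla^jk|\le\beta,\qquad\sup_{p\in M}\int_{B(p,\sqrt t)}|h(0)-k|^2\le\beta^2t^{n/2}.
\end{equation}
Then $\sum_{j=0}^2t^{j/2}|\nabla^j(h(t)-k)|\le C\beta$.
\end{lemma}
\begin{proof}
Choose $T_0$ so small that the norms defined by $g(s)$, $s\le T_0$, agree up to a factor $2$. The second bound in \eqref{khyp} then holds for each such $g(s)$, with $C\beta$ in place of $\beta$. The tensor $v(s)=h(s)-k$ satisfies
\begin{equation}\label{veq}
\partial_sv=\hat g^{ij}\nabla_i\nabla_jv+\nabla h*\nabla v+\nabla k*\nabla v+\Rm*v+E,
\end{equation}
where $E=\hat g^{ij}\nabla_i\nabla_jk+\nabla k*\nabla k+\Rm*k$. In particular $|E|\le C\beta/t$.

Fix $p\in M$ and let $\zeta=\exp(-d_{g(0)}(p,\cdot)/\sqrt t)$. Then $|\nabla\zeta|\le C\zeta/\sqrt t$ and $\int\zeta\le Ct^{n/2}$. Multiply \eqref{veq} by $2\zeta v$, integrate by parts, and use $|\nabla h|\le|\nabla v|+Ct^{-1/2}$. This gives
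\[
\frac d{ds}\int\zeta|v|^2\le\int\zeta\,(C_n|v|-1)|\nabla v|^2+C\int\zeta\Big(\frac{|v||\nabla v|}{\sqrt t}+|v|^2+\frac{\beta|v|}t\Big).
\]
We have $|v|\le3\e_n$, so we may assume that $C_n|v|\le1/2$. By Young's inequality, the right side is then at most $Ct^{-1}\big(\int\zeta|v|^2+\beta^2t^{n/2}\big)$. Covering $M$ by balls of radius $\sqrt t$ with bounded overlap shows that $\int\zeta|v(0)|^2\le C\beta^2t^{n/2}$. By Gronwall's inequality,
\begin{equation}\label{L2}
\int_{B(p,\sqrt t)}|v(s)|^2\le C\beta^2t^{n/2},\qquad\forall s\in[0,t].
\end{equation}

Now rescale $B(p,\sqrt t)\times[t/2,t]$ parabolically to unit size, and view \eqref{veq} as a linear parabolic system for $v$ with scalar principal part. By \eqref{standard}, \eqref{deturck} and \eqref{khyp}, its coefficients are bounded in $C^2$ and its source term has $C^2$ norm at most $C\beta$. The interior estimates for linear systems and \eqref{L2} give the required bound at $(p,t)$.
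\end{proof}

\subsection{A profile adapted to the modulus}

\begin{lemma}\label{profile}
Let $\omega$ be a modulus which is not Dini. There is a smooth function $\vartheta:(0,1]\to(0,1)$ such that
\begin{equation}\label{theta}
\vartheta(r)\le\omega(r^2),\qquad\vartheta^2\le r\vartheta'\le\vartheta/2,\qquad|(r\partial_r)^j\vartheta|\le C_j\vartheta,
\end{equation}
and such that $G(r):=\int_r^1\vartheta(u)\,du/u$ tends to $\infty$ as $r\to0$.
\end{lemma}
\begin{proof}
For $s\ge0$ let $m(s)=1/\omega(e^{-2s})$. Then $m$ is nondecreasing, $e^{-s/2}m(s)$ is nonincreasing, and $\int_0^\infty ds/m=\infty$. Let $\Lambda(s)=\int m(s+u)\psi(u)\,du$, where $\psi$ is a smooth probability density supported in $(0,1)$. We have $m\le\Lambda\le2m$, $0\le\Lambda'\le\Lambda/2$ and $|\Lambda^{(j)}|\le C_j\Lambda$.

Set $P=\Lambda+s+2$ and $\vartheta(e^{-s})=1/P(s)$. Since $1\le P'\le P/2$ and $r\vartheta'=P'/P^2$, we get \eqref{theta}. Suppose that $\int_0^\infty ds/P<\infty$. As $P$ is increasing, $s/P(s)\to0$. Hence $P\le2\Lambda\le4m$ for large $s$, which contradicts $\int_0^\infty ds/m=\infty$.
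\end{proof}

It follows from \eqref{theta} that $\vartheta$ is increasing and that
\begin{equation}\label{theta2}
\vartheta(r)/\sqrt r\ \text{ is nonincreasing},\qquad\vartheta(r)\ge c\sqrt r,\qquad G(r)\le\log(1/r)\le C\vartheta(r)/r .
\end{equation}

\section{Shortening curves without changing the flow}\label{sec:main}

We now turn to Theorem~\ref{main}. Fix $\omega$ and $F$ as in its statement. If $\Gamma\subset M$ is a smoothly embedded circle, then at points of $\Gamma$ we write $g=g^\parallel+g^\perp$ for the decomposition of a metric into its parts tangent and normal to $\Gamma$. The theorem will follow from two propositions.

\begin{prop}\label{static}
There is $\delta=\delta(n)>0$ with the following property. Let $g$ be a metric with $F<g$, let $\Gamma$ be a smoothly embedded circle, and let $a:\Gamma\to[0,\delta/2]$ be a smooth function such that
\begin{equation}\label{room}
F<e^{-2a}g^\parallel+g^\perp\quad\text{on }TM|_\Gamma .
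\end{equation}
Then there are smooth metrics $g_\rho$, defined for small $\rho>0$, such that
\[
g_\rho=e^{-2a}g^\parallel+e^{2\delta}g^\perp\ \text{ on }TM|_\Gamma,\qquad F<g_\rho,\qquad\liminf_{\rho\to0}\min R(g_\rho)\ge\min R(g).
\]
\end{prop}

\begin{prop}\label{dynamic}
Suppose in addition that the Ricci flow $g(t)$ of $g$ exists on $[0,T]$ and is strictly $\omega$-controlled. The metrics $g_\rho$ can be chosen so that the following hold as $\rho\to0$.
\begin{enumerate}
\item[(i)] For small $\rho$, the Ricci flow $g_\rho(t)$ of $g_\rho$ exists on $[0,T]$ and is strictly $\omega$-controlled.
\item[(ii)] There are diffeomorphisms $\Phi_\rho$ such that $\Phi_\rho\to\id$ uniformly and $(\Phi_\rho)_*g_\rho(t)\to g(t)$ in $C^\infty_{\mathrm{loc}}(M\times(0,T])$.
\item[(iii)] We have $d_{g_\rho(t)}\le d_{g(t)}+o(1)$, uniformly on $M\times M\times[0,T]$.
\end{enumerate}
\end{prop}

We first deduce the theorem, and prove the propositions afterwards.

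\subsection{Proof of Theorem~\ref{main}}

Since $\omega(t)/t\to\infty$, we can fix $T\le1$ so that the flow of $\bar g$ exists on $[0,T]$ and is strictly $\omega$-controlled. Call a metric $g$ \emph{admissible} if $F<g$, $\min R(g)>\kappa$, and its flow exists on $[0,T]$ and is strictly $\omega$-controlled. Fix $\e\in(0,T)$. We construct admissible metrics $g_k$ and diffeomorphisms $\Theta_k$, starting from $g_0=\bar g$ and $\Theta_0=\id$. Write $\tilde g_k(t)=(\Theta_k)_*g_k(t)$.

\medskip\noindent\emph{Steps.} In a step we choose $\Gamma$ and $a$ which satisfy \eqref{room} for $g_{k-1}$, and we set $g_k=(g_{k-1})_\rho$ and $\Theta_k=\Theta_{k-1}\circ\Phi_\rho$. By Propositions~\ref{static} and~\ref{dynamic}, we can take $\rho$ so small that $g_k$ is admissible and the following hold.
\begin{enumerate}
\item[(1)] $d_{g_k(t)}\le d_{g_{k-1}(t)}+2^{-k}$ for all $t\in[0,T]$.
\item[(2)] $\Theta_k$ and $\Theta_k^{-1}$ are uniformly within $\bar g$-distance $2^{-k}\e$ of $\Theta_{k-1}$ and $\Theta_{k-1}^{-1}$, respectively.
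\item[(3)] On $M\times[\e/k,T]$, we have $\tilde g_k\ge\exp(-2^{-k})\,\tilde g_{k-1}$, and $\tilde g_k-\tilde g_{k-1}$ has $C^{k+\lceil1/\e\rceil}$ norm at most $2^{-k}\e$ with respect to $\bar g$.
\end{enumerate}
In particular,
\begin{equation}\label{almostmono}
d_{g_k(t)}\le d_{g_j(t)}+2^{-j},\qquad\forall k\ge j,\ t\in[0,T].
\end{equation}

\noindent\emph{Rounds.} Let $x\ne y$ and $\eta>0$. We claim that from any admissible metric $g$, finitely many steps lead to a metric for which the distance from $x$ to $y$ is at most $d_F(x,y)+\eta$.

By Lemma~\ref{arcs}, there is an embedded arc $\gamma$ from $x$ to $y$ with $\ell_F(\gamma)<d_F(x,y)+\eta$. Extend it to an embedded circle $\Gamma$, with $g$-unit tangent $\mathbf t$. The function $F(\mathbf t)$ is upper semicontinuous and less than $1$. So there is a smooth $u:\Gamma\to(0,1)$ with
\[
u>F(\mathbf t)\qquad\text{and}\qquad\int_\gamma u\,d\ell_g<d_F(x,y)+\eta .
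\]
By compactness, $q:=\max F(\mathbf t)/u<1$. Choose $N\ge1$ so large that $q^2+e^{-2N\delta}<1$ and $N^{-1}\log(1/u)\le\delta/2$. If $\xi$ is normal to $\Gamma$ and $\alpha\in\R$, then by the Cauchy--Schwarz inequality
\[
F(\alpha\mathbf t+\xi)\le qu|\alpha|+|\xi|_g\le\big(q^2+e^{-2N\delta}\big)^{1/2}\big(u^2\alpha^2+e^{2N\delta}|\xi|_g^2\big)^{1/2}.
\]
That is,
\begin{equation}\label{CS}
F<u^2g^\parallel+e^{2N\delta}g^\perp\quad\text{on }TM|_\Gamma .
\end{equation}
Now perform $N$ steps along $\Gamma$ with $a=0$, and then $N$ steps along $\Gamma$ with $a=N^{-1}\log(1/u)$. None of these steps changes the normal spaces of $\Gamma$. In the first $N$ steps, \eqref{room} follows from admissibility. In the remaining steps, the right side of \eqref{room} is at least the right side of \eqref{CS}, so \eqref{room} holds again. At the end $\gamma$ has length $\int_\gamma u\,d\ell_g$, which proves the claim.

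\medskip\noindent\emph{Convergence of the initial distances.} Let $(x_i,y_i)$ be a dense sequence in $M\times M$ with $x_i\ne y_i$. Perform a round for each of these pairs in turn, with $\eta=1/i$. This defines $g_k$ for all $k$. We claim that
\begin{equation}\label{initconv}
d_{g_k}\to d_F\quad\text{uniformly.}
\end{equation}
Admissibility gives $d_{g_k}\ge d_F$. Fix $j$. There is a finite set of indices $i\ge j$ such that every pair $(x,y)$ lies within $d_{g_j}$-distance $2^{-j}$, in each coordinate, of one of the corresponding pairs $(x_i,y_i)$. Once these rounds are complete, \eqref{almostmono} and $d_F\le d_{g_j}$ give
\[
d_{g_k}(x,y)\le d_{g_k}(x_i,y_i)+4\cdot2^{-j}\le d_F(x_i,y_i)+\tfrac1j+5\cdot2^{-j}\le d_F(x,y)+\tfrac1j+7\cdot2^{-j}.
\]
This proves \eqref{initconv}.

\medskip\noindent\emph{The limiting flow.} By (3), the flows $\tilde g_k(t)$ converge in $C^\infty_{\mathrm{loc}}(M\times(0,T])$ to a Ricci flow $g(t)$. It is $\omega$-controlled and has $R\ge\kappa$, since the same is true of each $g_k(t)$. By (2), both $\Theta_k$ and $\Theta_k^{-1}$ converge uniformly. Their limits are inverse to each other, so $\Theta=\lim\Theta_k$ is a homeomorphism. For $t>0$,
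\[
d_{g(t)}(\Theta(x),\Theta(y))=\lim_{k\to\infty}d_{\tilde g_k(t)}(\Theta_k(x),\Theta_k(y))=\lim_{k\to\infty}d_{g_k(t)}(x,y).
\]
Applying \eqref{shrink} and \eqref{almostmono} to the right side, we obtain for every $j$ that
\[
d_F(x,y)-C_n\sqrt t\le d_{g(t)}(\Theta(x),\Theta(y))\le d_{g_j(t)}(x,y)+2^{-j}.
\]
Let $t\to0$ and then $j\to\infty$. By \eqref{initconv}, we get \eqref{attain}. The last assertion of the theorem follows from (2) and (3), since $\e$ was arbitrary. \qed

\subsection{Controlling the scalar curvature}\label{sec:static}

Here we prove Proposition~\ref{static}. The idea of expanding the normal directions while contracting the tangent direction, with a profile like $\log\log(1/r)$, is due to Kazaras and Xu \cite{KX1,KX2}. We need a version whose derivatives are bounded in terms of $\omega$.

Near $\Gamma$ we use finitely many Fermi charts $(z,x)$, where $z$ is arclength along $\Gamma$ and $x\in\R^{n-1}$. The form $dz$ and the distance $|x|$ to $\Gamma$ are defined on a whole tubular neighborhood. For $\lambda\in[0,1]$ put
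\[
g^\lambda=e^{-2a(z)\lambda}\,dz^2+e^{2\delta\lambda}(g-dz^2).
\]
Then $g^0=g$. We fix $\delta=\delta(n)$ so that $|g^\lambda-g|\le\e_n/4$ near $\Gamma$.

Let $r\in(0,1/4)$ be small, as specified below. Let $\chi=\chi(|x|)\in[0,1]$ be a smooth cutoff which equals $1$ for $|x|\le r$ and $0$ for $|x|\ge2r$. With $G$ as in Lemma~\ref{profile} and $0<\rho\le\sigma\le1/4$, set
\begin{equation}\label{phidef}
\varrho_\sigma=\sqrt{|x|^2+\sigma^2},\qquad\phi_\sigma=\chi\,\frac{G(\varrho_\sigma)}{G(\rho)}\in[0,1].
\end{equation}
We define $g_\rho$ by substituting $\lambda=\phi_\rho$ into $g^\lambda$, and we let $g_\rho=g$ outside the tube $|x|\le2r$. This is a smooth metric. It has the required form along $\Gamma$, where $\phi_\rho=1$.

By \eqref{room}, we have $F<g^\lambda$ along $\Gamma$ for all $\lambda\in[0,1]$. By upper semicontinuity and compactness, this remains true for $|x|\le2r$ if $r$ is small. Hence $F<g_\rho$.

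It remains to bound the scalar curvature. Write $\phi=\phi_\rho$, $\varrho=\varrho_\rho$ and $\vartheta=\vartheta(\varrho)$. In the rest of this subsection, constants do not depend on $r$ or $\rho$. In coordinates, the scalar curvature of a metric is $(g^{ik}g^{jl}-g^{ij}g^{kl})\partial_i\partial_jg_{kl}$ plus terms which are quadratic in the first derivatives. By the chain rule,
\[
R(g_\rho)=R(g)+A^{ij}\partial_i\partial_j\phi+O\big(\phi+|\partial\phi|+|\partial\phi|^2\big),
\]
where $A^{ij}=(g^{ik}g^{jl}-g^{ij}g^{kl})\partial_\lambda g_{kl}$ is computed for the family $g^\lambda$ at $\lambda=\phi$. As $\phi$ does not depend on $z$, only the block of $A$ in the $x$ variables matters. At $x=0$ we have $g^\lambda=e^{-2a\lambda}dz^2+e^{2\delta\lambda}dx^2$, so this block is $-2e^{-2\delta\lambda}\big((n-2)\delta-a\big)$ times the identity. Since $n\ge3$ and $a\le\delta/2$, we conclude that
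\begin{equation}\label{scal}
R(g_\rho)-R(g)\ge-b\,\Delta_x\phi-C\big(\phi+|\partial\phi|+|x||\partial^2\phi|+|\partial\phi|^2\big)
\end{equation}
for a function $b\ge\delta e^{-2\delta}$. Here $\Delta_x$ is the Euclidean Laplacian on $\R^{n-1}$.

The Euclidean gradient of $G(\varrho)$ is $-\vartheta x/\varrho^2$. By \eqref{theta},
\[
-\Delta_xG(\varrho)=\frac{\varrho\,\vartheta'(\varrho)|x|^2+\vartheta\big((n-3)|x|^2+(n-1)\rho^2\big)}{\varrho^4}\ge\frac{\vartheta^2}{\varrho^2},\qquad|\partial^2G(\varrho)|\le\frac{C\vartheta}{\varrho^2}.
\]
On $\{|x|\le r\}$, \eqref{scal} and \eqref{theta2} therefore give
\[
G(\rho)\big(R(g_\rho)-R(g)\big)\ge\Big(b-\frac C{G(\rho)}\Big)\frac{\vartheta^2}{\varrho^2}-\frac{C\vartheta}\varrho\ge\Big(b-\frac C{G(\rho)}-C\sqrt\varrho\Big)\frac{\vartheta^2}{\varrho^2}.
\]
This is nonnegative if $r$ and $\rho$ are small. We now fix $r$. On $\{|x|\ge r\}$ we have $\phi\to0$ in $C^2$ as $\rho\to0$, because $G(\rho)\to\infty$. So $R(g_\rho)\to R(g)$ uniformly there. \qed

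\subsection{Dissolving the drawstring}

Here we prove Proposition~\ref{dynamic} for the metrics of Section~\ref{sec:static}. Constants may depend on $g,\Gamma,a,r,\omega$ and $T$, but not on $\rho$ or $t$. Let $\hat g(t)=g(t)+h(t)$ solve \eqref{deturck} with $\hat g(0)=g_\rho$. We have $|h(0)|\le\e_n/4$. So by \eqref{standard}, the solution exists and satisfies $|h|\le\e_n/2$ on an interval $[0,T_0]$ independent of $\rho$. We may assume that $T_0\le1/16$ and that Lemma~\ref{compare} applies on this interval.

\medskip\noindent\emph{The main estimate.} Fix $t\in(0,T_0]$ and set
\[
\sigma=\max\{\rho,\sqrt t\},\qquad k=g^{\phi_\sigma}-g,\qquad\beta=\frac{\vartheta(\sqrt t)}{G(\rho)}\le\frac{\omega(t)}{G(\rho)} .
\]
Thus $k$ is the drawstring with the scales below $\sqrt t$ removed. We check \eqref{khyp}, with $C\beta$ in place of $\beta$. Clearly $|k|\le\e_n/4$. Since $\varrho_\sigma\ge\sqrt t$, it follows from \eqref{theta} and \eqref{theta2} that
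\[
\phi_\sigma\le\frac{G(\sqrt t)}{G(\rho)}\le\frac{C\beta}{\sqrt t},\qquad|\partial^j\phi_\sigma|\le\frac{C\vartheta(\varrho_\sigma)}{G(\rho)\,\varrho_\sigma^j}\le\frac{C\beta}{t^{j/2}}\quad(1\le j\le4).
\]
The tensor $g^\lambda-g$ is smooth in $(z,x,\lambda)$ and vanishes at $\lambda=0$. So the chain rule gives the second bound in \eqref{khyp}.

If $\sigma=\rho$, then $k=h(0)$. Otherwise $\sigma=\sqrt t$, and with $u=|x|/\sqrt t$ we have
\[
0\le G(\varrho_\rho)-G(\varrho_\sigma)\le\vartheta(\varrho_\sigma)\log\frac{\varrho_\sigma}{|x|}\le\vartheta(\sqrt t)\,(1+u^2)^{1/4}\log(1+u^{-2}).
\]
Hence $|h(0)-k|\le C\beta\big(1+\log_+(\sqrt t/|x|)\big)$. The logarithm is locally square integrable on $\R^{n-1}$, so the third bound in \eqref{khyp} holds as well. For small $\rho$, Lemma~\ref{compare} now yields
\begin{equation}\label{key}
|h(t)-k|+\sqrt t\,|h(t)|+\sqrt t\,|\nabla h(t)|+t|\nabla^2h(t)|\le\frac{C\omega(t)}{G(\rho)},\qquad\forall t\in(0,T_0].
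\end{equation}

\noindent\emph{Existence and (ii).} By \eqref{key}, $h(T_0)\to0$ uniformly as $\rho\to0$. By \eqref{standard}, the solution extends to $[0,T]$ for small $\rho$, and $h\to0$ uniformly on $M\times[\tau,T]$ for each $\tau>0$. Interpolating with the derivative bounds in \eqref{standard}, we see that this convergence is smooth.

The Ricci flow of $g_\rho$ is $g_\rho(t)=\Psi_t^*\hat g(t)$. The vector field generating $\Psi_t$ has size at most $C/(G(\rho)\sqrt t)$ for $t\le T_0$, and it tends to zero smoothly on each $[\tau,T]$. Therefore $\Psi_t\to\id$ uniformly on $M\times[0,T]$, and $\Psi_t\circ\Psi_T^{-1}\to\id$ smoothly on each $M\times[\tau,T]$. Put $\Phi_\rho=\Psi_T$. Then $(\Phi_\rho)_*g_\rho(t)=(\Psi_t\circ\Psi_T^{-1})^*\hat g(t)$, and (ii) follows.

\medskip\noindent\emph{Proof of (i).} It is enough to consider $\hat g(t)$, which is isometric to $g_\rho(t)$. By \eqref{key},
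\[
|\Rm(\hat g(t))|\le C\big(1+|\nabla h|^2+|\nabla^2h|\big)\le C+\frac C{G(\rho)}\,\frac{\omega(t)}t,\qquad t\le T_0 .
\]
Let $L(t)=\sqrt{t/\omega(t)}$, so that $L(0^+)=0$, and let $A>1$. There is $\tau>0$ such that $|\Rm(\hat g(t))|\le(AL(t))^{-2}$ for all $t\le\tau$ and all small $\rho$. After decreasing $\tau$, we have $\frac14g\le\hat g(t)\le4g$ for $t\le\tau$, and all $\hat g(t)$-balls of radius $AL(t)$ have volume at least $v_n(AL(t))^n$. Hence $\inj(\hat g(t))\ge c_nAL(t)$. Taking $A>1/c_n$ gives both strict inequalities on $(0,\tau]$. On $[\tau,T]$ they hold for small $\rho$, because they hold for $g(t)$ and $\hat g(t)\to g(t)$ smoothly.

\medskip\noindent\emph{Proof of (iii).} Off $\Gamma$ we have $|k|\le C\chi\,G(|x|)/G(\rho)$. Together with \eqref{key} and the convergence on $[T_0,T]$, this shows that $h\to0$ uniformly on compact subsets of $(M\setminus\Gamma)\times[0,T]$. Also $\hat g(t)\le Cg$ everywhere.

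Consider sequences $\rho_i\to0$, $t_i\to t$, $p_i\to p$ and $p_i'\to p'$. Let $\gamma$ be a smooth path from $p$ to $p'$ which meets $\Gamma$ at most at its endpoints. By dominated convergence, its length for $\hat g(t_i)$, with $\rho=\rho_i$, tends to $\ell_{g(t)}(\gamma)$. Since $\Psi_{t_i}(p_i)\to p$ and $\Psi_{t_i}(p_i')\to p'$, we get
\[
\limsup_{i\to\infty}d_{g_{\rho_i}(t_i)}(p_i,p_i')\le\ell_{g(t)}(\gamma).
\]
As $\Gamma$ has codimension at least two, the infimum of the right side over such paths is $d_{g(t)}(p,p')$. By compactness, this proves (iii). \qed

\section{Collapsing a manifold onto a polyhedron}\label{sec:poly}

A continuous map between compact metric spaces is \textbf{monotone} if it is surjective and has connected fibers. Under such a map, connected sets have connected preimages. In particular, compositions of monotone maps are monotone. We give $M$ the piecewise linear (PL) structure of a smooth triangulation \cite{Whi}, and we refer to \cite{RS} for standard facts from PL topology.

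\begin{prop}\label{monotone}
Let $X$ be a finite connected simplicial complex with $\dim X\le n-1$. If some continuous map $M\to X$ is surjective on $\pi_1$, then there is a monotone PL map $M\to X$.
\end{prop}

Walsh \cite{Wal} proved that a continuous monotone map exists, with no restriction on $\dim X$. We need to differentiate the map, so we give a proof of the PL statement in Sections~\ref{sec:fold} and~\ref{sec:realize}.

\subsection{Proof of Theorem~\ref{poly}}

It is clear that (c) implies (a).

\medskip\noindent\emph{(b) implies (c).} Let $f:M\to X$ be given by Proposition~\ref{monotone}, and subdivide so that $f$ is simplicial. For $\xi\in T_xM$ let
\[
F(\xi)=\max_{\Delta\ni x}\|D(f|_\Delta)\,\xi\|,
\]
where $\Delta$ runs over the closed $n$-simplices of $M$ and $\|\cdot\|$ is the norm of $X$. This is a length element. If $\gamma$ is a smooth path in one simplex of $M$, then all of these differentials agree on $\dot\gamma$, so $\ell_F(\gamma)$ is the length of $f\circ\gamma$. We claim that
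\begin{equation}\label{pullback}
d_F(x,y)=d_X(f(x),f(y)).
\end{equation}
For $x,y$ in open $n$-simplices, the inequality $\ge$ follows by using the transverse arcs of Lemma~\ref{arcs}. It extends to all $x,y$ by continuity.

For the converse, note that $d_X$ can be computed with paths made of finitely many segments, each in a simplex of the subdivision of $X$. Each such simplex is the isomorphic image of a simplex of $M$, so each segment has a lift of the same length. The fibers of $f$ are connected polyhedra. So consecutive lifts can be joined to each other, and the first and last can be joined to $x$ and $y$, by PL paths in fibers. These paths have $F$-length zero. This proves \eqref{pullback}, and (c) follows from Theorem~\ref{main}.

\medskip\noindent\emph{(a) implies (b).} Write $d_t=d_{g(t)}$ and consider only small $t$. By \eqref{shrink}, $d_t+C_n\sqrt t$ decreases to a pseudometric $d_0$ as $t\downarrow0$. The bound $d_0\le d_t+C_n\sqrt t$ shows that $d_0$ is continuous, so the convergence is uniform by Dini's theorem. Hence the metric quotient of $(M,d_0)$ is isometric to $X$. Let $f:M\to X$ be the quotient map.

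Given $\e\in(0,1/2)$, choose $\tau$ so that $|\Ric|\le\e/t$ on $(0,\tau]$. Then $d_0\le(\tau/t)^\e d_\tau+C_n\sqrt t$ for $t\le\tau$. Taking $t=d_\tau(x,y)^2$ for nearby points $x,y$, we see that $f$ is H\"older continuous with exponent $1-2\e$. So $X$ has Hausdorff dimension at most $n/(1-2\e)$. Letting $\e\to0$ and using $\dim X\ne n$, we get $\dim X<n$.

Let $\eta_t=\sup|d_t-d_0|$. The closed $d_t$-ball of radius $\eta_t$ about $x$ is connected, contains the fiber $f^{-1}(f(x))$, and lies in $\{d_0(x,\cdot)\le2\eta_t\}$. The fiber is thus a Hausdorff limit of connected sets, so $f$ is monotone. Lift $f$ to the connected cover of $X$ associated with the subgroup $f_*\pi_1(M)$. The lift is constant on each fiber of $f$, so it descends to a continuous section of the cover. The cover is therefore trivial, which means that $f_*$ is onto. \qed

\subsection{Expanding and folding complexes}\label{sec:fold}

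A \emph{complex over $X$} is a connected polyhedron $W$, obtained by gluing finitely many simplices along faces, with a map $p:W\to X$ which sends each simplex of $W$ affinely and bijectively onto a simplex of $X$. Distinct simplices of $W$ may have the same vertices. We use two operations; the second is modeled on Stallings' folds of graphs \cite{Sta}.
\begin{itemize}
\item An \emph{expansion} attaches to a vertex $w$ a new copy of a simplex of $X$ which contains $p(w)$.
\item A \emph{fold} identifies two distinct simplices which have a common vertex and the same image in $X$. Their corresponding faces are identified too.
\end{itemize}

\begin{lemma}\label{moves}
Suppose that $\dim X\le n-1$ and that $W'$ is obtained from $W$ by an expansion or a fold. If there is a monotone PL map $q:M\to W$, then there is a monotone PL map $M\to W'$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{monotone}, given Lemma~\ref{moves}]
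By simplicial approximation, we may assume that the given map $f:M\to X$ is simplicial. Take a copy of $f(\Delta)$ for each simplex $\Delta$ of $M$, and glue the copy of $f(\Delta')$ into the copy of $f(\Delta)$ whenever $\Delta'\subset\Delta$. This gives a complex $W$ over $X$ and a factorization $f=p\circ q$. Each fiber of $q$ is a union of convex sets $\Delta\cap f^{-1}(y)$ which are linked by nonempty intersections. So $q$ is monotone. Also, $p$ is surjective on $\pi_1$.

It remains to turn $W$ into $X$ by finitely many operations. A fold lowers the number of simplices, so we can always fold until no fold is possible. Doing this to $W$ gives $W_0$. To get $W_{j+1}$, perform one expansion for each pair consisting of a vertex $w$ of $W_j$ and a simplex containing $p(w)$, and then fold as long as possible.

In the direct limit $W_\infty$, each vertex $w$ lies in exactly one simplex over each simplex containing $p(w)$. So $W_\infty\to X$ is a connected covering. It is surjective on $\pi_1$, and hence an isomorphism. Since $X$ is finite, the inverse factors through some $W_j$, so $W_j$ contains a copy $X'$ of $X$. As $W_j$ admits no fold, every simplex with a vertex in $X'$ lies in $X'$. By connectedness, $W_j=X'$.
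\end{proof}

\subsection{Proof of Lemma~\ref{moves}}\label{sec:realize}

We first define a map which thickens fibers. On each simplex of a complex, with barycentric coordinates $(x_v)$, let
\[
S(x)_v=(2x_v-\mu)_+,
\]
where $\mu$ is chosen so that the new coordinates sum to $1$. On a $j$-simplex we have $\mu\ge1/(j+1)$. So the formula is compatible with passing to faces, and it defines a PL self-map $S$ of the complex. Let $b_\tau$ denote the barycenter of $\tau$. The following properties are read off from the formula.
\begin{enumerate}
\item[(S1)] If $y$ lies in a simplex $\tau$, then $S^{-1}(y)\cap\tau$ is convex and contains $(y+b_\tau)/2$. Applying this also to the smallest simplex containing $y$, we see that these convex sets have a common point. So $S$ is monotone.
\item[(S2)] $S$ maps a neighborhood of each simplex into that simplex. It maps the connected open set $U_w=\{x:x_w>x_v+\frac12\text{ for all }v\ne w\}$ to the vertex $w$.
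\end{enumerate}
Below, $I=[0,1]$. We will use the fact that deleting an open ball from the interior of a connected polyhedron in a manifold of dimension at least two leaves it connected.

\medskip\noindent\emph{Expansions.} Suppose that a $j$-simplex $\tau$ is attached at $w$. The boundary $\Sigma=\partial(\tau\times I^{n+1-j})$ is a PL $n$-sphere. Its projection to $\tau$ is monotone, since the fibers are cubes or spheres of dimension $n-j\ge1$. Compose both this projection and $q$ with $S$. The two fibers over $w$ then have nonempty interior. Form the connected sum $M\#\Sigma\cong M$ along balls in these interiors. The two maps combine to give a monotone PL map onto $W'$.

\medskip\noindent\emph{Folds.} Suppose that the $j$-simplices $\tau_0,\tau_1$ have a common vertex $w$ and are folded to a simplex $\tau$ of $W'$. Let $\pi:W\to W'$ be the quotient map, and write $w$ also for $\pi(w)$. Set
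\[
\tau^+=\tfrac34\tau+\tfrac14b_\tau,\qquad B=\tau^+\times I^{n-j},
\]
and define $\tau_i^+\subset\tau_i$ in the same way. Let $c:B\to\tau$ be the projection to $\tau^+$ followed by $S$.

\smallskip\emph{Step 1: two standard boxes.} Replace $q$ by $S\circ q$. By (S2), for $i=0,1$ some open subset of $M$ is now mapped onto a subset of $\tau_i$ with nonempty interior. So $q$ is affine of rank $j$, with values in $\tau_i$, on some smaller open set. There we find a PL ball $B_i$, a product of a small simplex in $\Int\tau_i$ with $I^{n-j}$, on which $q$ is the projection.

Choose PL homeomorphisms of $\tau_0$ and $\tau_1$ which fix the boundaries and take the small simplices onto $\tau_0^+$ and $\tau_1^+$. Extend them over $W$ by coning, and compose $q$ with the result. We now have disjoint copies $B_0,B_1\subset M$ of $B$ on which $q$ is the projection to $\tau_0^+$ and $\tau_1^+$, respectively.

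\smallskip\emph{Step 2: joining the boxes.} The open set $q^{-1}(U_w)$ is connected and meets both boxes. Within it, join the boxes by a thin PL $1$-handle, attached along discs $E_i\subset\partial B_i$. The union $Q$ of the boxes and the handle is a ball. Let $q_1=S\circ q$. Then $q_1=w$ on the handle, and $\pi\circ q_1=c$ on each box.

Let $O$ be the part of $\partial B$ which projects into $U_w$. It contains both discs, and $c=w$ on it. It is also connected: moving the first coordinate linearly to the vertex $w^+$ of $\tau^+$ nearest to $w$ joins any point of $O$, within $O$, to $\{w^+\}\times I^{n-j}$. By the disc theorem, a PL homeomorphism of $\partial B$ supported in $O$ takes $E_0$ to $E_1$.

Let $D_i=\partial B_i\setminus\Int E_i$. We have obtained a PL homeomorphism $\alpha:D_0\to D_1$ with $c\circ\alpha=c$. By first reflecting one factor of $I^{n-j}$, we can give $\alpha$ either orientation. For one of the two orientations, there is a PL homeomorphism $D_0\times I\to Q$ which is the identity on $D_0\times\{0\}$ and is $\alpha$ on $D_0\times\{1\}$. Indeed, one extends these maps over the side of the handle and then cones. Using this homeomorphism, define
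\[
q'=\pi\circ q_1\ \text{ on }M\setminus\Int Q,\qquad q'(x,s)=c(x)\ \text{ on }Q\cong D_0\times I .
\]
The two definitions agree on $\partial Q$, so $q':M\to W'$ is a PL map.

\smallskip\emph{Step 3: the fibers of $q'$.} Over $W'\setminus\tau$, the fibers of $q'$ are fibers of the monotone map $q_1$. Let $y\in\tau$, with preimages $y_i\in\tau_i$. Put $Z_i=q_1^{-1}(y_i)\setminus\Int Q$ and $Y=c^{-1}(y)\cap D_0$. Then
\[
(q')^{-1}(y)=Z_0\cup Z_1\cup(Y\times I).
\]
The set $q_1^{-1}(y_i)$ is connected and meets $Q$. So every component of $Z_i$ meets $\partial Q$, and hence meets $Y\times I$. The fiber is therefore nonempty and connected whenever $Y$ is.

Let $K=S^{-1}(y)\cap\tau^+$. By (S1), $K$ is convex and nonempty, and
\[
c^{-1}(y)\cap\partial B=(K\times\partial I^{n-j})\cup\big((K\cap\partial\tau^+)\times I^{n-j}\big).
\]
This set is connected if $n-j\ge2$. It is also connected if $y\in\partial\tau$, since then $S^{-1}(y)$ meets $\partial\tau$ and so $K$ meets $\partial\tau^+$. Removing $\Int E_0$ matters only for $y=w$, and it preserves connectedness because $n\ge3$. So $Y$ is connected in both cases.

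The remaining case is $j=n-1$ and $y\in\Int\tau$. Here $q_1^{-1}(y_i)\cap Q$ is a segment crossing $B_i$, and $Y\times I$ consists of two segments from $Z_0$ to $Z_1$. It suffices to show that $Z_i$ is connected. If it is not, it has two components, each containing one endpoint of the segment in $B_i$. Let $N$ be a compact polyhedral neighborhood of one component in $M\setminus\Int Q$ which misses the other. Since $\dim W\le n-1$, the set $\Int\tau_i$ is open in $W$. For generic $y'$ near $y_i$, the fiber $q_1^{-1}(y')$ is a closed $1$-manifold which misses the frontier of $N$ in $M\setminus\Int Q$. Its intersection with $N$ is then a compact $1$-manifold with exactly one boundary point, which is impossible. Hence $q'$ is monotone. \qed

\end{document}
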